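\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,stmaryrd}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dTV}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calC}{\mathcal{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\title{Uniqueness and exponential decay of correlations imply Strong Spatial Mixing in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

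\begin{document}
\maketitle

\begin{abstract}
Weak and strong mixing are conditions on the worst boundary condition in a finite volume. We show that in dimension two both follow from two properties of the infinite system: the translation-invariant Gibbs measure is unique, and its correlations decay exponentially. This holds for every bounded translation-invariant interaction of finite range, with any spin space, and also for hard core models. No correlation inequality, graphical representation or small parameter is needed. As a consequence, the pressure of a planar model with finitely many spin values can be singular only where phases coexist or correlations fail to decay exponentially. In dimension three the same two properties do not even imply weak mixing.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

\subsection{Mixing in lattice models}

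There are two ways to say that a lattice model is not at a phase transition. The physical one concerns the infinite system: there is a single phase, and its correlations decay exponentially. The mathematical theory rests on a second one, which concerns arbitrary boundary conditions. \emph{Weak mixing} asks that their influence decay exponentially with the distance to the boundary. \emph{Strong mixing} asks that it decay with the distance to the place where the boundary condition is changed. Strong mixing on unions of large squares, also called restricted complete analyticity, is the classical route to analyticity of the pressure and to logarithmic Sobolev inequalities \cite{DS87,SZ92,MO94,Mar99}.

Martinelli, Olivieri and Schonmann \cite{MOS94} proved that in dimension two weak mixing implies strong mixing on squares. Their theorem was extended to random interactions by van den Berg \cite{vdB97}, and to planar FK percolation by Alexander \cite{Ale04}. Ott \cite{Ott25} gave a new proof, which covers many non-Markovian models and bounds the flow of information by a percolation process. These general results start from weak mixing. They leave open whether the physical description implies the mathematical one.

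The difficulty is the following. A boundary condition around a square of side $n$ can have probability $e^{-Cn}$ in the infinite system. Decay of correlations at rate $c$ only controls the effect of events of probability much larger than $e^{-cn}$, and $c$ is in general much smaller than $C$. See \cite{YK26} for a recent discussion of this distinction. The gap has been bridged for models with additional structure, such as the Ising model \cite{SS95} and the Potts model with large $q$ \cite{EFSS97}. The closest general result is due to Alexander \cite{Ale98}. He derives weak mixing in dimension two from uniqueness, exponential decay of a suitable \emph{connectivity}, and a \emph{coupling property} which turns absence of connections into agreement between configurations. FK percolation provides such a structure, but a general interaction does not come with one.

We prove that no such structure is needed (Theorem~\ref{thm:main}). Section~\ref{sec:appI} draws the consequences for the pressure and for Glauber dynamics. Section~\ref{sec:appII} shows that, when phases coexist, a phase with exponentially decaying correlations is isolated from the others. Appendix~\ref{sec:3d} shows that the main theorem fails in dimension three.

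\subsection{Notation and constants}

Unless stated otherwise, the constants $C,c>0$ depend only on the interaction and on the constants in \ref{hyp:dec} below. Their values may change between occurrences.

We write $|x|$ for the sup-norm on $\Z^2$, $\dd$ for the associated distance, $\llbracket p,q\rrbracket=[p,q]\cap\Z$, and $\Lambda_n=\llbracket-n,n\rrbracket^2$. The integer $R\ge1$ is the range of the interaction. For $A\subset\Z^2$ put
\[
A^{+r}=\{x:\dd(x,A)\le r\},\qquad \partial A=A^{+R}\setminus A,\qquad \Gamma(A)=\{x\in A:\dd(x,A^c)\le R\}.
\]
A \emph{rectangle} is a product of two finite integer intervals, and its \emph{sides} are their cardinalities. We call $\Gamma(A)$ the \emph{frame} of the rectangle $A$.

The $\sigma$-algebra generated by the spins in $A$ is $\calF_A$. For a function, $f\in\calF_A$ means that $f$ is bounded and $\calF_A$-measurable, and $f$ is \emph{local} if this holds for a finite $A$. The translate of $f$ by $x$ is $f_x$. The marginal of a measure $\nu$ on $A$ is $\nu|_A$. Inequalities between measures are meant on all events.

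\subsection{Models}

Let $(S,\lambda)$ be a standard Borel probability space. An \emph{interaction} is a translation-invariant family of measurable functions $\Phi_X:S^X\to\R\cup\{+\infty\}$, indexed by the finite non-empty sets $X\subset\Z^2$, with $\Phi_X=0$ when $\operatorname{diam}X>R$. Throughout, we assume that:
\begin{itemize}
\item the finite values of the $\Phi_X$ are uniformly bounded;
\item there is a set $S_0\subset S$ of \emph{safe spins}, with $\lambda(S_0)>0$, such that each $\Phi_X$ is finite on $S_0^X$, and a finite value of $\Phi_X$ stays finite when some spins are replaced by safe ones.
\end{itemize}
We fix one safe spin and call it $0$.

\begin{example}
Every bounded interaction of finite range qualifies, with $S_0=S$. This includes Ising, Potts and $O(N)$ models with couplings of any sign. Hard core lattice gases qualify, the empty site being safe. So do hard disks in the plane, if the spin is the configuration in a unit cell and $\lambda$ is its Poisson law.
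\end{example}

Let $\Omega$ be the set of configurations on which all the $\Phi_X$ are finite. A configuration on $A$ is \emph{admissible} if its extension by $0$ is in $\Omega$. Two admissible configurations on sets at distance larger than $R$ form an admissible one. For finite $V$ and $\xi\in\Omega$, let $\mu_V^\xi$ be the law of the configuration which equals $\xi$ outside $V$ and has distribution
\[
\frac1{Z_V^\xi}\exp\Big(-\sum_{X\cap V\ne\varnothing}\Phi_X(\omega\,\xi_{V^c})\Big)\lambda^V(d\omega)
\]
inside $V$. This distribution and $Z_V^\xi$ depend only on $\xi_{\partial V}$.

A probability measure $\nu$ on $\Omega$ is \emph{Gibbs in $V$} if $\nu=\int\mu_V^\xi\,\nu(d\xi)$. It is then Gibbs in every subset of $V$. After conditioning on the spins in a set $A$, it is still Gibbs in $V\setminus A$. A \emph{Gibbs measure} is Gibbs in every finite set.

The model is \emph{weakly mixing} if there are $C,c>0$ such that, for all finite $A\subset V$ and all $\xi,\xi'\in\Omega$,
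\begin{equation}\label{eq:WM}
\dTV\big(\mu_V^\xi|_A,\mu_V^{\xi'}|_A\big)\le C\sum_{x\in A}\sum_{y\notin V}e^{-c|x-y|}.
\end{equation}
It is \emph{strongly mixing} on a family of volumes if there are $C,c>0$ such that, for all $V$ in the family, all $A\subset V$ and all $\xi,\xi'\in\Omega$,
\begin{equation}\label{eq:SM}
\dTV\big(\mu_V^\xi|_A,\mu_V^{\xi'}|_A\big)\le C\sum_{x\in A}\sum_{y\notin V}\one_{\xi_y\ne\xi'_y}\,e^{-c|x-y|}.
\end{equation}

\subsection{Hypotheses}

Both hypotheses concern the infinite system only.
\begin{enumerate}[label=(Uni),leftmargin=1.6cm]
\item\label{hyp:uni} There is exactly one translation-invariant Gibbs measure $\mu$.
\end{enumerate}
\begin{enumerate}[label=(Dec),leftmargin=1.6cm]
\item\label{hyp:dec} There are $C_0,a,c_0>0$ such that, for all finite $A,B$ and all $f\in\calF_A$, $g\in\calF_B$,
\[
|\mu(fg)-\mu(f)\mu(g)|\le C_0(|A|+|B|)^a\,\|f\|_\infty\|g\|_\infty\,e^{-c_0\dd(A,B)}.
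\]
\end{enumerate}
Hypothesis~\ref{hyp:uni} only excludes a first-order transition. It carries no rate, and it says nothing about Gibbs measures that are not translation invariant.

\subsection{Main result}

An \emph{$L$-block} is a square of the form $Lx+\llbracket1,L\rrbracket^2$ with $x\in\Z^2$.

\begin{theorem}\label{thm:main}
For every interaction on $\Z^2$ as above, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \ref{hyp:uni} and \ref{hyp:dec} hold.
\item The model is weakly mixing.
\item For some $L$, the model is strongly mixing on the family of all rectangles and all finite unions of $L$-blocks.
\end{enumerate}
\end{theorem}

The new content is that (i) implies (ii) and (iii). The proof does not use the theorem of \cite{MOS94}, and so it also extends that theorem to general spin spaces.

\begin{remark}
Neither hypothesis can be dropped. The plus phase of the low-temperature Ising model satisfies \ref{hyp:dec}, and the critical Ising model satisfies \ref{hyp:uni}. The safe spins cannot be dropped either (Remark~\ref{rem:safe}). Hypothesis~\ref{hyp:dec} concerns all local functions, with a polynomial dependence on their supports. We do not know whether decay of the two-point functions of fixed observables would be enough.
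\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

Until Section~\ref{sec:conclude}, $\mu$ is a translation-invariant Gibbs measure satisfying \ref{hyp:dec}. Hypothesis~\ref{hyp:uni} is assumed too, but it enters only through Lemma~\ref{lem:average}.

\subsection{Mechanism of the proof}

Let $\nu$ be Gibbs in a box of side $n$. By finite energy, its density with respect to $\mu$ in a smaller box is at most $e^{Cn}$. The main step replaces this bound by $e^{o(n)}$.

To do so, we sample $\nu$ and $\mu$ independently and exchange the two samples inside a rectangle, across a layer of large but fixed width. Up to a small error, the cost of the exchange is a sum of local terms along the layer. Decay of correlations shows that these terms have small mean under $\mu$. Uniqueness shows that they have almost the same mean under $\nu$, on average over the position of the layer. In dimension two, a density $e^{o(n)}$ is beaten by the decay $e^{-cn}$. So rectangles of side $n$ forget every boundary condition placed at some distance $o(n)$.

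This estimate improves itself. Once long thin rectangles forget the boundary condition, most of a curve can be sampled in pieces that ignore it. This lowers the density bound, and \ref{hyp:dec} then shrinks the required distance. After three rounds, a curve of length $n$ can be made independent of the boundary condition with probability $n^{-o(1)}$. Many such curves surround any boundary site, so one of them stops a disagreement created there.

Exchanging two samples inside a region is an old device, see \cite{vdBM94,She05}. The last step, in which many attempts compensate for a finite energy cost, follows the idea of \cite{MOS94,Ott25}. Lemma~\ref{lem:upgrade} is in the spirit of the passage from mixing to ratio mixing in \cite{Ale98}.

\subsection{Finite energy and averaging}

\begin{lemma}\label{lem:FE}
There is $b\ge1$ such that the following hold for all finite $F\subset V$ and all $\xi,\xi'\in\Omega$.
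\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\log Z_V^\xi-\log Z_V^{\xi'}|\le b\,\#\{y\in\partial V:\xi_y\ne\xi'_y\}$.
\item $|\log Z_V^\xi-\log Z_{V\setminus F}^{0_F\xi}|\le b|F|$.
\item The density of $\mu_V^\xi|_F$ with respect to $\lambda^F$ lies in $[e^{-b|F|},e^{b|F|}]$ at every $\omega$ such that $\omega\,0_{V\setminus F}\,\xi_{V^c}\in\Omega$. It vanishes at all other $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the set of disagreements in $\partial V$, and let $G=D^{+R}\cap V$. Take a configuration in $V$ with finite energy under $\xi$, and put arbitrary safe spins on $G$. The result has finite energy under $\xi'$, because a term meeting $D$ sees only safe spins in $V$. The two energies differ by at most $C|D|$. Integrating gives $Z_V^{\xi'}\ge\lambda(S_0)^{|G|}e^{-C|D|}Z_V^\xi$, which proves (a).

Next, $Z_V^\xi=\int Z_{V\setminus F}^{\omega\xi}\,e^{-H(\omega)}\lambda^F(d\omega)$. The integral runs over the $\omega$ described in (c), and $H$ collects the terms meeting $F$ but not $V\setminus F$. By (a), the integrand is within a factor $e^{C|F|}$ of $Z_{V\setminus F}^{0_F\xi}$. The domain of integration contains $S_0^F$. This proves (b) and (c).
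\end{proof}

We will use two further facts. Let $f\in\calF_A$ and let $V\supset A$ be finite. Write $\mu_V^{\cdot}(f)$ for the function $\xi\mapsto\mu_V^\xi(f)$, which belongs to $\calF_{\partial V}$. Applying \ref{hyp:dec} with $g$ the sign of $\mu_V^\cdot(f)-\mu(f)$ gives
\begin{equation}\label{eq:typical}
\mu\big(|\mu_V^\cdot(f)-\mu(f)|\big)\le C_0(|A|+|\partial V|)^a\,\|f\|_\infty\,e^{-c_0\dd(A,V^c)}.
\end{equation}
Also, if $\nu$ is Gibbs in a rectangle $A$, then $\nu$ and $\mu$ have the same conditional law in $A$ given the spins on the frame. Therefore, whenever one side exists,
\begin{equation}\label{eq:frame}
\frac{d\nu|_A}{d\mu|_A}=\frac{d\nu|_{\Gamma(A)}}{d\mu|_{\Gamma(A)}}.
\end{equation}

\begin{lemma}\label{lem:average}
For every local $f$ and every $\varepsilon>0$, there is $k$ with the following property. If $Q$ is a square of side $k$ and $\nu$ is Gibbs in $Q$, then
\[
\sum_{x\in Q}|\nu(f_x)-\mu(f)|\le\varepsilon|Q|.
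\]
\end{lemma}

\begin{proof}
Suppose that each $k$ has a counterexample $(Q_k,\nu_k)$. Define $\bar\nu_k(g)=|Q_k|^{-1}\sum_{x\in Q_k}\nu_k(g_x)$. By Lemma~\ref{lem:FE}(c), the marginal of $\bar\nu_k$ on a fixed finite set $F$ is at most $e^{b|F|}\lambda^F$, up to a part of mass $o(1)$. Weak-$*$ compactness in $L^\infty(\lambda^F)$ and a diagonal argument give a subsequence converging on all local functions. The limit is translation invariant. It is Gibbs because $\mu_V^\cdot(g)$ is local whenever $g$ is. By \ref{hyp:uni}, it equals $\mu$.

Let $f\in\calF_A$ with $A$ finite, and put $g=|\mu_{A^{+r}}^\cdot(f)-\mu(f)|$. By \eqref{eq:typical} we can fix $r$ so that $\mu(g)<\varepsilon/2$. For all but $o(|Q_k|)$ sites $x\in Q_k$ we have $x+A^{+r}\subset Q_k$, and then $|\nu_k(f_x)-\mu(f)|\le\nu_k(g_x)$. So the average of $|\nu_k(f_x)-\mu(f)|$ over $Q_k$ is at most $\bar\nu_k(g)+o(1)$. This is less than $\varepsilon$ far along the subsequence, a contradiction.
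\end{proof}

\subsection{Exchanging two samples}

A \emph{horizontal bar} of length $n$ is a translate of $\llbracket1,n\rrbracket\times\llbracket1,R\rrbracket$. Vertical bars are defined by exchanging the axes.

Given integers $\ell\ge w\ge R$, consider the \emph{tile} $T=\llbracket1,\ell\rrbracket\times\llbracket1,w\rrbracket$ and the two bars along its long sides,
\[
P=\llbracket1,\ell\rrbracket\times\llbracket1-R,0\rrbracket,\qquad P'=\llbracket1,\ell\rrbracket\times\llbracket w+1,w+R\rrbracket.
\]
For $\sigma,\sigma'\in\Omega$, let $z(\sigma,\sigma')=\log Z_T^\zeta$, where $\zeta$ equals $\sigma$ on $P$, $\sigma'$ on $P'$, and $0$ elsewhere. Define the local function
\[
h(\sigma)=\int\big[z(\sigma,\sigma')+z(\sigma',\sigma)-z(\sigma,\sigma)-z(\sigma',\sigma')\big]\,\mu(d\sigma').
\]
Let $h'$ be defined in the same way from the vertical tile $\llbracket1,w\rrbracket\times\llbracket1,\ell\rrbracket$. Translates of these two tiles are also called tiles. For any tile $T$, we write $h_T$ for the corresponding translate of $h$ or $h'$.

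\begin{lemma}\label{lem:tile}
For every $\varepsilon\in(0,1)$ there are $\ell,w$ with $R\le w\le\varepsilon\ell$ and $|\mu(h)|,|\mu(h')|\le\varepsilon\ell$.
\end{lemma}

\begin{proof}
Fix an integer $K$ with $c_0K>2bR+1$. We first claim that if $I$ is a bar of large length $n$, and $B$ is a finite set with $\dd(I,B)>Kn$, then
\begin{equation}\label{eq:fat}
\dTV\big(\mu|_{I\cup B},\ \mu|_I\otimes\mu|_B\big)\le e^{-n}.
\end{equation}
Given $\sigma_I=\omega$, the spins outside $I$ have a density $f$ with respect to $\mu$. Its value at $\sigma$ is the ratio of the densities of $\mu_I^\sigma|_I$ and $\mu|_I$ at $\omega$. So $f\in\calF_{\partial I}$, and $f\le e^{2bRn}$ by Lemma~\ref{lem:FE}(c). Outside $V=I^{+Kn}$ the density is $\mu_V^\cdot(f)$. By \eqref{eq:typical}, its $L^1(\mu)$ distance to $1$ is at most $Cn^ae^{2bRn-c_0Kn}$. This proves \eqref{eq:fat}.

We now cover most of $P$ by bars that are almost independent. Fix integers $k\ge1/\varepsilon$ and $j$ such that $(1-\frac1{2K+3})^j\le\frac{\varepsilon}{8bR}$. For a large integer $N$, set
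\[
w=N(2K+3)^j,\qquad \ell=kw.
\]
Cut $P$ into $k$ pieces of length $w$, and repeat the following operation $j$ times. From each remaining piece, of length $(2K+3)n$ say, select the central bar of length $n$. This leaves two pieces of length $(K+1)n$. All lengths are integers, every selected bar has length at least $N$, and at most $k2^j$ bars are selected. Their union $U$ satisfies $|P\setminus U|\le\varepsilon\ell/(8b)$.

A selected bar of length $n$ is at distance more than $Kn$ from $P'$ and from all bars selected before it. Applying \eqref{eq:fat} once for each bar, we see that the joint law of the spins on the selected bars and on $P'$ is within $k2^je^{-N}$ of the product of its marginals. Hence
\[
\dTV\big(\mu|_{U\cup P'},\ \mu|_U\otimes\mu|_{P'}\big)\le 2k2^je^{-N}.
\]

Let $\tilde z$ be defined like $z$, but with the spins on $P\setminus U$ replaced by $0$. By Lemma~\ref{lem:FE}(a), $|z-\tilde z|\le\varepsilon\ell/8$, and the oscillation of $\tilde z$ is at most $2bR\ell$. Therefore
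\[
|\mu(h)|=2\,\Big|\iint z(\sigma,\sigma')\,\mu(d\sigma)\mu(d\sigma')-\int z(\sigma,\sigma)\,\mu(d\sigma)\Big|\le\frac{\varepsilon\ell}2+8bR\ell\,k2^je^{-N}.
\]
This is at most $\varepsilon\ell$ for large $N$. The same argument applies to $h'$.
\end{proof}

In the next lemma, and wherever it is used, $C$ does not depend on $\varepsilon$, $\ell$ or $w$.

\begin{lemma}\label{lem:swap}
Let $\varepsilon,\ell,w$ be as in Lemma~\ref{lem:tile}, and let $D$ be a rectangle with sides between $R$ and $n$. There are a local function $\chi_D$ and a family $\calT(D)$ of at most $4n/\ell$ tiles, each lying in $D^{+w}\setminus D$ with a long side against $D$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\nu$ is Gibbs in $D^{+w}$ and $E\in\calF_D$, then $\nu(\one_E\,e^{\chi_D})\le\mu(E)$.
\item $|\chi_D|\le Cn$ and $\big|\chi_D-\sum_{T\in\calT(D)}h_T\big|\le C(\varepsilon n+\ell w)$.
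\end{enumerate}
\end{lemma}

\begin{proof}
Put $V=D^{+w}$ and $W=V\setminus D$. Let $Z(\sigma,\sigma')$ be the partition function in $W$ with boundary condition $\sigma$ on $D$ and $\sigma'$ outside $V$. This boundary condition is admissible because $w\ge R$. Define
\[
\chi(\sigma,\sigma')=\log\frac{Z(\sigma',\sigma)\,Z(\sigma,\sigma')}{Z(\sigma,\sigma)\,Z(\sigma',\sigma')},\qquad \chi_D(\sigma)=\int\chi(\sigma,\sigma')\,\mu(d\sigma').
\]

(a) The density of $\mu_V^\xi|_D$ at an admissible $\alpha$ is $p(\alpha)Z(\alpha,\xi)/Z_V^\xi$, where $p(\alpha)=\exp(-\sum_{X\subset D}\Phi_X(\alpha))$. Take $\sigma\sim\mu_V^\xi$ and $\sigma'\sim\mu_V^{\xi'}$ independent. Multiplying the joint density of $(\sigma_D,\sigma'_D)$ by $e^\chi$ exchanges the roles of $\xi$ and $\xi'$. Hence
\[
\iint\one_E(\sigma)\,e^{\chi(\sigma,\sigma')}\,\mu_V^\xi(d\sigma)\,\mu_V^{\xi'}(d\sigma')=\mu_V^{\xi'}(E).
\]
Integrate over $\xi\sim\nu$ and $\xi'\sim\mu$, and apply Jensen's inequality in $\sigma'$.

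(b) The first bound is Lemma~\ref{lem:FE}(a). For the second, remove $R$ sites from both ends of each side of $D$. Along what remains, place as many tiles as possible at mutual distance $R+1$. All tiles are then at distance more than $R$ from each other. The uncovered set $F\subset W$ satisfies $|F|\le C(wn/\ell+\ell w)$.

By Lemma~\ref{lem:FE}(b), putting the spin $0$ on $F$ changes $\log Z(\sigma,\sigma')$ by at most $b|F|$. The resulting partition function factorises over the tiles. The boundary condition seen by a tile differs from the one used to define $z$ only at $Cw$ sites near its short sides. By Lemma~\ref{lem:FE}(a), this costs a further $Cw$ per tile. Apply this to the four partition functions in $\chi$, and note that the combination defining $h$ is the same whichever long side of the tile faces $D$. Since $w\le\varepsilon\ell$, the bound follows.
\end{proof}

\subsection{Boundary conditions have density $e^{o(n)}$}

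For $r\ge R$, let $J(n,r)$ be the least $J\ge0$ such that
\[
\nu|_A\le e^J\,\mu|_A
\]
for every rectangle $A$ with sides at most $n$ and every $\nu$ that is Gibbs in $A^{+r}$. It is non-decreasing in $n$ and non-increasing in $r$.

\begin{proposition}\label{prop:small}
For every $\delta\in(0,1]$, we have $J(n,\lfloor\delta n\rfloor)=o(n)$.
\end{proposition}

\begin{proof}
Fix $\varepsilon$ and take $\ell,w$ from Lemma~\ref{lem:tile}. Let $n$ be large and $r=\lfloor\delta n\rfloor$, and take $A$ and $\nu$ as in the definition of $J$. For $t$ in $\calI=\llbracket r/3,2r/3\rrbracket$, let $D_t=A^{+t}$. The tiles of $\calT(D_t)$ are at distance $t+1$ from $A$, so different values of $t$ use different tiles.

The conditional measure $\nu'=\nu(\cdot\mid\calF_A)$ is Gibbs in $A^{+r}\setminus A$. Apply Lemma~\ref{lem:average} to $h$, with $\varepsilon\delta$ in place of $\varepsilon$, and partition $\Z^2$ into squares of the resulting side $k$. For large $n$, the squares meeting our tiles lie in $A^{+r}\setminus A$, so their total area is at most $9n^2$. Do the same for $h'$. This gives
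\[
\sum_{t\in\calI}\ \sum_{T\in\calT(D_t)}|\nu'(h_T)-\mu(h_T)|\le18\,\varepsilon\delta n^2\le C\varepsilon n|\calI|.
\]
Each $\calT(D_t)$ has at most $12n/\ell$ tiles, and $\mu(h_T)\ge-\varepsilon\ell$. With Lemma~\ref{lem:swap}(b) we obtain, for large $n$ and almost surely,
\[
\frac1{|\calI|}\sum_{t\in\calI}\nu(\chi_{D_t}\mid\calF_A)\ge-C\varepsilon n.
\]
For $E\in\calF_A$, Lemma~\ref{lem:swap}(a) and Jensen's inequality now give
\[
\mu(E)\ge\frac1{|\calI|}\sum_{t\in\calI}\nu\big(\one_Ee^{\chi_{D_t}}\big)\ge\nu\Big(\one_E\exp\Big[\frac1{|\calI|}\sum_{t\in\calI}\nu(\chi_{D_t}\mid\calF_A)\Big]\Big)\ge e^{-C\varepsilon n}\nu(E).
\]
As $\varepsilon$ was arbitrary, the proposition follows.
\end{proof}

Let $m(n)$ be the least integer $r\ge R$ such that
\[
\tfrac12\,\mu|_A\le\nu|_A\le2\,\mu|_A
\]
for every rectangle $A$ with sides at most $n$ and every $\nu$ that is Gibbs in $A^{+r}$. It is non-decreasing in $n$. The next lemma is where the dimension matters.

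\begin{lemma}\label{lem:upgrade}
Let $r=r(n)\le n$ satisfy $r/\log n\to\infty$ and $J(7n,r)=o(r)$. Then $m(n)\le4r$ for large $n$. In particular, $m(n)=o(n)$.
\end{lemma}

\begin{proof}
Let $A$ have sides at most $n$ and let $\nu$ be Gibbs in $A^{+4r}$. Take $E\in\calF_A$. If $\mu(E)=0$ then $\nu(E)=0$, since $J(7n,r)<\infty$. Otherwise put
\[
f=\frac{\mu_{A^{+r}}^\cdot(E)}{\mu(E)},\qquad g=\frac{d\nu|_{A^{+3r}}}{d\mu|_{A^{+3r}}}.
\]
Both functions have mean $1$ under $\mu$ and are bounded by $e^{J(7n,r)}$. The first depends on the spins in $\partial(A^{+r})$. By \eqref{eq:frame}, the second depends on those in $\Gamma(A^{+3r})$. For large $n$, these two sets are at distance at least $r$, and each has at most $Cn$ sites. Since $\nu(E)/\mu(E)=\nu(f)=\mu(fg)$, Hypothesis~\ref{hyp:dec} gives
\[
\Big|\frac{\nu(E)}{\mu(E)}-1\Big|\le Cn^a\,e^{2J(7n,r)-c_0r}\longrightarrow0.
\]
For the last assertion, take $r=\lfloor\delta n\rfloor$ with $\delta$ arbitrarily small and use Proposition~\ref{prop:small}.
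\end{proof}

\subsection{Sampling a curve in pieces}

The \emph{sleeve of width $u$} of a bar is the rectangle obtained by thickening it by $u$ on both sides, without lengthening it. For $n\ge R$, let $\kappa(n)$ be the least integer $\kappa\ge0$ with the following property. Every bar $I$ of length at most $n$ has a subset $U$ and a probability measure $\pi$ on $S^U$ such that
\[
|I\setminus U|\le\kappa\qquad\text{and}\qquad 2^{-\kappa}\pi\le\nu|_U\le2^\kappa\pi
\]
for every $\nu$ that is Gibbs in the sleeve of $I$ of width $m(n)$. Choosing $U=\varnothing$ shows that $\kappa(n)\le Rn$.

\begin{lemma}\label{lem:rec}
If $m(n)\le n$, then $\kappa(n)\le1+2\kappa(m(n))$. Consequently, $\kappa(n)\le n^{o(1)}$.
\end{lemma}

\begin{proof}
Let $u=m(n)$. Split $I$ into two end bars $I_1,I_2$ of length at most $u$ and a middle part $I_0$. We do this so that either $I_0$ is empty or both end bars have length exactly $u$. Then $I_0^{+u}$ lies in the sleeve of $I$, so $\nu|_{I_0}$ is within a factor $2$ of $\mu|_{I_0}$.

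The sleeves of $I_1$ and $I_2$ of width $m(u)\le u$ lie in the sleeve of $I$. They are disjoint from each other and from $I_0$. So $\nu$ is still Gibbs in each of them after conditioning on the rest of $I$. Let $(U_1,\pi_1)$ and $(U_2,\pi_2)$ be given by the definition of $\kappa(u)$. Conditioning successively on $I_0$ and $U_1$ shows that $U=I_0\cup U_1\cup U_2$ and $\pi=\mu|_{I_0}\otimes\pi_1\otimes\pi_2$ work with $\kappa=1+2\kappa(u)$.

For any $\delta\in(0,1)$, we have $m(n)\le\delta n$ for large $n$. Iterating the recursion gives $\kappa(n)\le C_\delta\,n^{\log2/\log(1/\delta)}$.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $V$ be finite. Let $\Gamma\subset V$ be the disjoint union of a set $F$ and of $k$ bars of length at most $n$. Suppose that the sleeve of width $m(n)$ of each bar lies in $V$ and meets no other bar. Put $N=k\kappa(n)+|F|$. Then there is a probability measure $\pi$ on $S^\Gamma$ such that every $\nu$ that is Gibbs in $V$ satisfies
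\[
e^{-CN}\pi\le\nu|_\Gamma\le e^{CN}\mu|_\Gamma.
\]
\end{lemma}

\begin{proof}
Let $U$ be the union of the subsets attached to the bars, and let $\pi_0$ be the product of the attached measures. Successive conditioning gives $2^{-N}\pi_0\le\nu|_U\le2^N\pi_0$. The same holds for $\mu$, so $\nu|_U\le4^N\mu|_U$.

The set $G=\Gamma\setminus U$ has at most $N$ sites. Condition on $\sigma_U$ and apply Lemma~\ref{lem:FE}(c) in the volume $G$. Under $\nu$, the conditional density of $\sigma_G$ is at least $e^{-bN}$ on $S_0^G$. This gives the lower bound, with $\pi=\pi_0\otimes\lambda(\cdot\mid S_0)^G$.

The same density is at most $e^{bN}$, and it vanishes unless $\sigma_\Gamma$ is admissible. Under $\mu$, the conditional density of $\sigma_G$ is at least $e^{-bN}$ whenever $\sigma_\Gamma$ is admissible, by Lemma~\ref{lem:FE}(c) in the volume $\Gamma^{+R}\setminus U$. This gives the upper bound.
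\end{proof}

\begin{proposition}\label{prop:boot}
For large $n$ we have $m(n)\le n^{1/3}$. Moreover, $\kappa(n)=o(\log n)$.
\end{proposition}

\begin{proof}
Suppose that $s\ge1$ is such that $m(n)\le n^{1/s}$ for large $n$. We show that the same holds with $s$ replaced by any $s'\in(s,s+1)$. Put
\[
r=\lfloor n^{1/s'}/4\rfloor,\qquad u=\lfloor r/4\rfloor,\qquad p=\lfloor u^s\rfloor,
\]
so that $m(p)\le u$ for large $n$.

Let $A$ have sides at most $7n$ and let $\nu$ be Gibbs in $A^{+r}$. The frame of $A^{+2u}$ consists of four $R\times R$ corners and four bars. Cut these bars into at most $C(n/p+1)$ bars of length at most $p$. Their sleeves of width $u$ lie in $A^{+r}$. No sleeve meets another bar, because sleeves do not extend lengthwise and opposite sides of the frame are at distance more than $u$. By Lemma~\ref{lem:curve}, \eqref{eq:frame} and Lemma~\ref{lem:rec},
\[
J(7n,r)\le C(n/p+1)(\kappa(p)+1)\le n^{1-s/s'+o(1)}+n^{o(1)}.
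\]
This is $o(r)$ because $1-s/s'<1/s'$. Lemma~\ref{lem:upgrade} gives $m(n)\le4r\le n^{1/s'}$.

The value $s=1$ is allowed by Lemma~\ref{lem:upgrade}. Three applications of the above reach $s=3$. The recursion of Lemma~\ref{lem:rec} then arrives at a bounded scale after at most $\log_3\log n+C$ steps. Hence $\kappa(n)\le C(\log n)^{\log2/\log3}$.
\end{proof}

\subsection{Stopping a disagreement}

\begin{lemma}\label{lem:cut}
The following holds for all large integers $\rho$. Let $V$ be a union of at most four rectangles, let $y\notin V$, and let $\xi,\xi'\in\Omega$ agree on $V^c\setminus\{y\}$. Then $\mu_V^\xi$ and $\mu_V^{\xi'}$ can be coupled so that they agree outside $y+\Lambda_\rho$ with probability at least $1-e^{-\sqrt\rho}$.
\end{lemma}

\begin{proof}
Take $y=0$, and put $u=m(3\rho)\le(3\rho)^{1/3}$. The corners of the rectangles have at most $16$ distinct coordinates. Call $t\in\llbracket\rho/2,\rho\rrbracket$ \emph{regular} if it differs by more than $u+R$ from the absolute value of each of them. We can choose regular values $t_1<\dots<t_k$ with gaps larger than $u+R$ and with $k\ge c\rho^{2/3}$. Put $t_0=0$.

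Let $t=t_j$ and $\Gamma_j=V\cap\Gamma(\Lambda_t)$. Consider the top bar of the frame of $\Lambda_t$, corners excluded. By regularity, the vertical range of each of the four rectangles contains either all or none of the rows of its sleeve of width $u$. So the part of this bar inside $V$ is a disjoint union of at most four bars, whose sleeves lie in $V$. The same is true on the three other sides. All these sleeves avoid $\Lambda_{t_{j-1}}$. Thus $\Gamma_j$ satisfies the hypotheses of Lemma~\ref{lem:curve} in the volume $V\setminus\Lambda_{t_{j-1}}$, with $N\le16\kappa(3\rho)+4R^2=o(\log\rho)$.

We sample the two configurations outwards. Suppose that both have been sampled in $V\cap\Lambda_{t_{j-1}}$. The two conditional laws are Gibbs in $V\setminus\Lambda_{t_{j-1}}$, so their marginals on $\Gamma_j$ both dominate $e^{-CN}\pi$. We couple these marginals maximally, and they agree with probability at least $e^{-CN}=\rho^{-o(1)}$. We then sample the rest of $V\cap\Lambda_{t_j}$ from the conditional laws.

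If the configurations agree on $\Gamma_j$, they induce the same boundary condition on $V\setminus\Lambda_{t_j}$, and we complete them identically. Otherwise we go on to $j+1$, or complete them independently if $j=k$. All $k$ attempts fail with probability at most $(1-\rho^{-o(1)})^{c\rho^{2/3}}\le e^{-\sqrt\rho}$.
\end{proof}

\subsection{Concluding the proof}\label{sec:conclude}

\begin{proof}[Proof that \textup{(i)} implies \textup{(iii)}]
Let $L\ge R$ be large. Let $V$ be a union of at most four rectangles, contained in a square of side $L$. Apply Lemma~\ref{lem:cut} with $\rho=\lceil(\log L)^3\rceil$. Changing one boundary spin then creates, in expectation, at most
\[
k_L=(2\rho+1)^2+L^2e^{-\sqrt\rho}=o(L)
\]
disagreements in $V$. If two boundary conditions differ at $j$ sites of $\partial V$, we can pass from one to the other by $2j$ admissible single-site changes, going through the spin $0$. Composing the couplings gives one with at most $2jk_L$ expected disagreements. It is built from finitely many maximal couplings and conditional laws, so it depends measurably on the boundary conditions. Fix $L$ so that $16e^2Rk_L\le L/2$.

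The rest is the argument of Dobrushin and Shlosman \cite{DS85}. Let $\Lambda$ be a rectangle or a finite union of $L$-blocks. Let $\varnothing\ne A\subset\Lambda$ and $\xi,\xi'\in\Omega$, and put $a_x=e^{-\dd(x,A)/L}$. Choose a coupling $(\sigma,\sigma')$ of $\mu_\Lambda^\xi$ and $\mu_\Lambda^{\xi'}$ which minimises $\sum_{x\in\Lambda}a_xp_x$, where $p_x=\mathbb P(\sigma_x\ne\sigma'_x)$. A minimiser exists because the cost is lower semicontinuous for a Polish topology on $S$. Note that $p_x=\one_{\xi_x\ne\xi'_x}$ for $x\notin\Lambda$.

For any square $Q$ of side $L$, the set $V=Q\cap\Lambda$ is a union of at most four rectangles. Resampling both configurations in $V$ with the coupling above gives another coupling of the same two measures. Any $x\in V$ and $z\in\partial V$ are at distance at most $2L$, so $a_x\le e^2a_z$. Minimality therefore gives
\[
\sum_{x\in V}a_xp_x\le2e^2k_L\sum_{z\in\partial V}a_zp_z.
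\]
Sum this over all $Q$. Each $x\in\Lambda$ appears $L^2$ times on the left. A site $z\in\Lambda$ appears on the right only if $z\in\partial Q$, which happens for at most $8RL$ squares. A site $z\notin\Lambda$ appears at most $9L^2$ times. By the choice of $L$,
\[
\frac{L^2}2\sum_{x\in\Lambda}a_xp_x\le18e^2k_LL^2\sum_{z\notin\Lambda}a_z\one_{\xi_z\ne\xi'_z}.
\]
Since $\dTV(\mu_\Lambda^\xi|_A,\mu_\Lambda^{\xi'}|_A)\le\sum_{x\in A}p_x\le\sum_{x\in\Lambda}a_xp_x$, this is \eqref{eq:SM} with $c=1/L$.
\end{proof}

\begin{proof}[Proof that \textup{(iii)} implies \textup{(ii)}]
Given $A\subset V$, let $V'$ be the union of the $L$-blocks contained in $V$. Every site outside $V'$ is within distance $L$ of $V^c$. If $A\not\subset V'$, then \eqref{eq:WM} is trivial for large $C$. Otherwise, both measures are Gibbs in $V'$. Apply \eqref{eq:SM} in $V'$, and compare each term $y\notin V'$ with the term of a nearby site of $V^c$.
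\end{proof}

\begin{proof}[Proof that \textup{(ii)} implies \textup{(i)}]
By \eqref{eq:WM}, the marginals of $\mu_V^\xi$ on any finite set converge in total variation as $V\uparrow\Z^2$, uniformly in $\xi$. The limit is the unique Gibbs measure, so it is translation invariant. Applying \eqref{eq:WM} with $V=A^{+(\dd(A,B)-1)}$ gives \ref{hyp:dec}.
\end{proof}

\section{Application I: Analyticity and dynamics}\label{sec:appI}

In this section $S$ is finite, $\lambda$ is uniform and $\Phi$ takes finite values. We use three classical results.
\begin{itemize}
\item The pressure is differentiable at $\Phi$ in every finite-range direction if and only if \ref{hyp:uni} holds \cite[Chapter 16]{Geo11}.
\item Suppose that \eqref{eq:SM} holds on all finite volumes. Then it also holds for all nearby interactions of a given range, and the partition functions have no zeros in a complex neighbourhood of $\Phi$ that is independent of the volume and of the boundary condition. In particular, the pressure is analytic at $\Phi$ \cite{DS87}.
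\item Under the same assumption, the logarithmic Sobolev inequality holds uniformly in the volume and the boundary condition \cite{SZ92}.
\end{itemize}
If each $L$-block is regarded as a single spin, then condition (iii) of Theorem~\ref{thm:main} gives \eqref{eq:SM} on all finite volumes. The first two results then yield the following.

\begin{corollary}\label{cor:analytic}
Suppose that the pressure is differentiable at $\Phi$ in every finite-range direction, and that the translation-invariant Gibbs measure satisfies \ref{hyp:dec}. Then the pressure is analytic at $\Phi$ in every finite-dimensional space of finite-range interactions. Moreover, \ref{hyp:uni} and \ref{hyp:dec} hold in a neighbourhood of $\Phi$ in that space.
\end{corollary}

Thus every singularity of the pressure in dimension two is either a first-order transition or a point at which exponential decay of correlations fails.

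\begin{corollary}\label{cor:LSI}
Suppose that \ref{hyp:uni} holds and that the infinite-volume heat-bath dynamics has a spectral gap in $L^2(\mu)$. Then, for some $L$, the logarithmic Sobolev inequality holds uniformly over all finite unions of $L$-blocks and all boundary conditions.
\end{corollary}

\begin{proof}
It suffices to check \ref{hyp:dec}, since block and single-site Dirichlet forms are comparable by Lemma~\ref{lem:FE}. Let $P_t$ be the semigroup and $\gamma$ the gap. Take $f\in\calF_A$ and $g\in\calF_B$, both bounded by $1$, and let $t=\delta\,\dd(A,B)$ with $\delta>0$ small. Finite speed of propagation \cite[Section 3]{Mar99} gives
\[
\|P_t(fg)-P_tf\,P_tg\|_\infty\le C(|A|+|B|)e^{-c\,\dd(A,B)}.
\]
Now $\mu(fg)=\mu(P_t(fg))$, and the covariance of $P_tf$ and $P_tg$ is at most $e^{-2\gamma t}$ in absolute value.
\end{proof}

\section{Application II: Coexisting phases}\label{sec:appII}

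We return to general spin spaces. Lemmas~\ref{lem:tile} and~\ref{lem:swap} do not use uniqueness, so they also apply when phases coexist.

\begin{theorem}\label{thm:isolated}
Let $\mu$ be a translation-invariant Gibbs measure on $\Z^2$ satisfying \ref{hyp:dec}. There are two local functions $h,h'$ and $\eta>0$ such that every ergodic translation-invariant Gibbs measure $\nu\ne\mu$ satisfies
\[
|\nu(h)-\mu(h)|+|\nu(h')-\mu(h')|>\eta.
\]
\end{theorem}

\begin{proof}
Take $\varepsilon\in(0,\frac12)$ small, take $\ell,w,h,h'$ from Lemma~\ref{lem:tile}, and put $\eta=\varepsilon\ell$. Suppose that $\nu$ violates the conclusion, and let $D=\Lambda_{n+R}$. By Lemma~\ref{lem:swap}(b), $\nu(\chi_D)\ge-C\varepsilon n$ for large $n$.

Choose a local $f$ with $2\delta:=|\nu(f)-\mu(f)|>0$. By ergodicity, after replacing $f$ by a spatial average we may assume that $\nu(|f-\nu(f)|)\le\varepsilon\delta$. For large $n$, the function $\mu_{\Lambda_n}^\cdot(f)$ is a conditional expectation of $f$ under $\nu$. Hence the event
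\[
E=\big\{|\mu_{\Lambda_n}^\cdot(f)-\mu(f)|\ge\delta\big\}\in\calF_D
\]
has $\nu(E)\ge1-\varepsilon$. Since $|\chi_D|\le Cn$, it follows that $\nu(\chi_D\mid E)\ge-C\varepsilon n$. Lemma~\ref{lem:swap}(a) and Jensen's inequality give $\mu(E)\ge\frac12e^{-C\varepsilon n}$. But \eqref{eq:typical} gives $\mu(E)\le e^{-c_0n/2}$ for large $n$. This is a contradiction if $C\varepsilon<c_0/2$.
\end{proof}

This statement is also specific to the plane. In a three-dimensional stack of independent low-temperature Ising layers, the plus phase is a limit of ergodic states in which a small fraction of the layers are in the minus phase.

\appendix

\section{A counterexample in dimension three}\label{sec:3d}

The $\Z_2$ lattice gauge theory has spins $\sigma_e=\pm1$ on the edges of $\Z^3$, three per site. Its Hamiltonian is $-\beta\sum_p\prod_{e\in p}\sigma_e$, where the sum runs over plaquettes. The sensitivity of gauge theories to boundary conditions is well known. Borgs \cite{Bor84} constructed non-translation-invariant states in dimension four, and slow mixing in dimension three is studied in \cite{SPKL26}. We only need a Peierls argument.

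\begin{proposition}
For large $\beta$, this model satisfies \ref{hyp:uni} and \ref{hyp:dec}, but it is not weakly mixing.
\end{proposition}

\begin{proof}
The \emph{flux} of a configuration is the set of dual edges crossing the plaquettes with product $-1$. It is an even subgraph of the dual lattice. Put $x=e^{-2\beta}$.

Resample the edges interior to the cube $[-n,n]^3$, and let $G$ be the dual graph on its unit cells. The boundary condition prescribes the set $O$ of odd vertices of the flux $\gamma$ in $G$, and $O$ lies in the outer layer of $G$. Since the cube is a ball, all subgraphs with odd set $O$ arise from the same number of configurations. So $\gamma$ has probability proportional to $x^{|\gamma|}$ among these subgraphs.

Let $\calC$ be the union of the components of $\gamma$ meeting $O$, and let $\gamma_0$ be any subgraph with odd set $O$. Taking symmetric differences with $\gamma_0$ shows that the partition function is at least $x^{|\gamma_0|}$ times the one for $O=\varnothing$. So each value of $\calC$ with $k$ edges has probability at most $x^{k-|\gamma_0|}$. There are at most $2^{|O|}M^k$ such values, with $M$ an absolute constant. For $Mx\le\frac12$ we get
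\begin{equation}\label{eq:peierls}
\mathbb P(|\calC|\ge k)\le2^{|O|+1}\,x^{-|\gamma_0|}(Mx)^k.
\end{equation}

Given $\calC$, the other components form a polymer gas. The polymers are the connected even subgraphs of $G$ avoiding $\calC$, and a polymer with $k$ edges has activity $x^k$. For small $x$, the cluster expansion \cite{KP86} gives an infinite-volume law $P_\infty$ with three properties. It satisfies \ref{hyp:dec}. Its component sizes have exponential tails. Finally, in any allowed region the gas is locally close to $P_\infty$ far from the boundary of that region, uniformly in the region.

\smallskip
\emph{Uniqueness.} We can choose $\gamma_0$ in the outer layer of $G$, so $|O|,|\gamma_0|\le Cn^2$. By \eqref{eq:peierls}, $|\calC|\le C'n^2$ with probability tending to $1$, uniformly in the boundary condition. So a vanishing fraction of the cube is near $\calC$, and the flux of every translation-invariant Gibbs measure has law $P_\infty$. Gibbs measures are gauge invariant, so they are determined by the law of their flux. This proves \ref{hyp:uni}.

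\smallskip
\emph{Decay.} Sample the flux from $P_\infty$. For each component, take a configuration with that flux which equals $1$ at distance more than $1$ from its bounding box. Multiply these configurations, and apply an independent uniform gauge transformation. The result has law $\mu$. Outside an event of probability $C|A|e^{-cr}$, the spins in $A$ are determined by the flux and the gauge variables within distance $r$ of $A$. Taking $r=\dd(A,B)/3$ transfers \ref{hyp:dec} from $P_\infty$ to $\mu$.

\smallskip
\emph{Failure of weak mixing.} Take a boundary condition whose flux is a single vertical line through the middle of the cube. Then $O$ consists of two cells, one on the top face and one on the bottom face, and we can take $|\gamma_0|=2n-1$. If $M^3x<1$, then \eqref{eq:peierls} shows that $|\calC|<3n$ with probability tending to $1$. On this event the two cells are joined by a path with at most $n$ horizontal edges, which stays within distance $n/2$ of the line. So $[-2n/3,2n/3]^3$ contains a flux path with at least $n$ edges. For the boundary condition identically $1$, the latter event has probability at most $Cn^3(Mx)^n$. The two laws on the inner cube are therefore at total variation distance tending to $1$.
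\end{proof}

\begin{remark}\label{rem:safe}
The same argument applies to random even subgraphs of $\Z^2$ with small edge weight $x$. This is a planar finite-range model with hard constraints and no safe spin. It satisfies \ref{hyp:uni} and \ref{hyp:dec}, and it is not weakly mixing.
\end{remark}

\end{document}
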